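\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Nearly Isometric Embedding Is Tractable up to Dimension Three\\ and Hard Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Embedding a finite metric space into $\R^k$ with small distortion is a basic task in data analysis. For fixed $k$, an isometric embedding is easy to find when it exists, while for $k\geq3$ it is NP-hard to tell constant distortion from polynomial distortion. We study the regime in between, where an $n$-point metric of aspect ratio $\Delta$ is promised to embed with distortion $1+\eps$. For $k\leq3$, we give a polynomial time algorithm with distortion $(2\Delta)^{O(\eps^{1/12})}$. If $\eps^{1/12}\log n$ is small, it achieves $1+O(\eps^{1/12}\log n)$, whatever the aspect ratio. For every $k\geq4$ and $\eta>0$, we prove that it is NP-hard to tell distortion $1+n^{-\Omega(1)}$ from distortion $n^{1/k-\eta}$, even for subsets of $\R^{k+1}$ of polynomial aspect ratio. Thus, unless $\mathrm P=\mathrm{NP}$, the tractability of isometric embedding survives small relative errors exactly in dimensions one, two and three.
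\end{abstract}

\section{Introduction}

Visualization, localization and molecular reconstruction all ask for coordinates in a low dimensional space that reproduce given distances. The distortion of an injective map $F$ from a metric space $(X,d)$ to $\R^k$ is
\[
\max_{x\neq y}\frac{\|F(x)-F(y)\|}{d(x,y)}\cdot\max_{x\neq y}\frac{d(x,y)}{\|F(x)-F(y)\|},
\]
and $c_k(X)$ denotes its infimum over $F$. We fix $k$ and consider the following problem:
\begin{equation}\label{problem}
\text{given $(X,d)$ with } c_k(X)\leq1+\eps,\quad\text{find } F:X\to\R^k \text{ of small distortion.}
\end{equation}
It models distances in $\R^k$ that are all measured with a small relative error. When $\eps=0$, it is solved by factorizing a Gram matrix of rank at most $k$ \cite{Schoenberg}. When $\eps>0$, the error of this factorization is proportional to the diameter, and it can destroy the short distances. Each scale then has to be reconstructed separately. Every such reconstruction is determined only up to an orthogonal matrix, and the difficulty is to choose these matrices consistently.

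\subsection{Related Work}

Work on minimum distortion has two main lines. (1) Algorithms. Without a bound on the dimension, the problem is a semidefinite program \cite{LLR}. In $\R^k$, a random projection gives distortion $O(n^{2/k}\log^{3/2}n)$ for every metric \cite{Matousek}. B\u{a}doiu et al. \cite{BCIS} gave algorithms for the line, and we do not claim the case $k=1$ as new. (2) Hardness. Inapproximability is known for the line \cite{BCIS} and the plane \cite{MS,ESZ}. The closest result to ours is due to Matou\v{s}ek and Sidiropoulos \cite[Theorem 1.2]{MS}: for every $k\geq3$, it is NP-hard to distinguish $c_k(X)\leq D_0$ from $c_k(X)\geq n^{c/k}$, where $c>0$ is universal and $D_0$ is a constant depending on $k$. This leaves open whether $D_0$ can be taken close to $1$, that is, whether problem (\ref{problem}) is hard. To our knowledge, neither a hardness result of this kind nor an algorithm with guarantees like ours was known for any $k\geq2$. Results for additive error \cite{BDHI}, least squares error \cite{ABH} and the number of violated distances \cite{BDMN} do not bound the distortion.

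Our proofs use several known techniques. Gluing local Euclidean models over all scales goes back to Reifenberg \cite{Reifenberg}; see \cite{CC} for metric spaces and \cite{DT} for sets with holes. There the models have one fixed dimension. Here a ball may look like a point, a segment, a sheet or a solid, depending on its center and radius. We choose anchor points by maximal volume \cite{GT}, and we control the orthogonal ambiguity of a factor by the polar decomposition of its square anchor block, as Li and Lin \cite{LiLin} do in low rank optimization. The halving argument in Theorem \ref{thm:log} is familiar from quasi-linear maps \cite{KP}. In the reduction, the passage from a net to a continuous map and the approximate inverse follow \cite{MS}, where the latter argument is credited to V\"ais\"al\"a. Linking numbers encode truth values also in \cite{MTW}.

\subsection{Our Contributions}

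We locate the dimension at which problem (\ref{problem}) becomes hard.
\begin{enumerate}
\item For $k\leq3$, we give a deterministic algorithm whose running time is polynomial in the input size and $1/\eps$. Its distortion is $1+O(\eps^{1/12}\log n)$ when $\eps^{1/12}\log n$ is small (Theorem \ref{thm:log}), and $(2\Delta)^{O(\eps^{1/12})}$ for every small $\eps$ (Theorem \ref{thm:holder}).
\item For $k\geq4$, we replace the constant $D_0$ of \cite{MS} by $1+n^{-\Omega(1)}$ (Theorem \ref{thm:hard}). The hard instances are subsets of $\R^{k+1}$, so even removing one dimension is hard. The gap is $n^{1/k-\eta}$, and the exponent is optimal up to a factor of $2$ by \cite{Matousek}.
\item On inputs of polynomial aspect ratio, these results give a dichotomy (Corollary \ref{cor}). In particular, $D_0$ cannot be taken close to $1$ on such inputs when $k=3$, unless $\mathrm P=\mathrm{NP}$.
\end{enumerate}

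\subsection{Notations and Assumptions}

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\B(x,r)$ for a closed ball of $X$, and $\Delta$ for the ratio of the largest to the smallest nonzero distance. For a map $A$ on $X$, we abbreviate $A[x,y]=A(x)-A(y)$. A \emph{rotation} is an element of $SO(k)$. An \emph{$r$-net} is a maximal subset whose pairwise distances exceed $r$; every point is within $r$ of it. The symbol $O(t)$ stands for a number, vector or matrix of norm at most a constant times $t$. The constant is absolute, except in Section \ref{sec:hard}, where it may depend on $k$.

\subsubsection{Assumptions}

Sections \ref{sec:models}--\ref{sec:analysis} and Appendix B use the following assumption.

\begin{assumption}
We have $k\leq3$, and $\eps$ is below a sufficiently small absolute constant. There is a map $\varphi:X\to\R^k$, unknown to the algorithm, with $d(x,y)\leq\|\varphi[x,y]\|\leq(1+\eps)d(x,y)$.
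\end{assumption}

Scale $d$ so that the smallest distance is $2$. Fix a rational $\alpha$ with $\eps^{1/12}\leq\alpha\leq2\eps^{1/12}$, so that $\sqrt\eps\leq\alpha^6$. Let $r_j=\alpha^{-2j}$, and let $J$ be the least integer with $r_J>2\Delta$. Then $J=O(\log 2\Delta)$. Choose an $r_j$-net $N_j$ for $0\leq j\leq J$. Thus $N_0=X$ and $N_J$ is a single point. Objects indexed by points of different nets are regarded as different. Because of $\varphi$, a ball of radius $O(r)$ contains $O(1)$ points of an $r$-net.

\subsubsection{Polar decomposition}

A square matrix $Z$ can be written as $Z=Q(Z^TZ)^{1/2}$ with $Q$ orthogonal, and we call $Q$ a polar factor. We need two standard facts, which are proved in Appendix A.

\begin{lemma}\label{lem:polar}
(a) If $Y,Z\in\R^{k\times k}$ and $\|Y^TY-Z^TZ\|\leq t$, then $\|Z-UY\|\leq\sqrt t$ for some orthogonal $U$.

(b) If $S$ is a convex combination of rotations within distance $\beta<1/2$ of $I$, then its polar factor $Q$ is a rotation and $\|Q-S\|\leq2\beta^2$.
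\end{lemma}

\section{Oriented Local Models}\label{sec:models}

We first reconstruct each ball with an error that is small compared with its radius. For $q\in N_j$, let $\D_q=\B(q,100r_j)$.

\begin{lemma}\label{lem:model}
For each $q\in N_j$ we can compute a map $L_q:\D_q\to\R^k$ such that, for some orthogonal $U_q$,
\[
L_q[x,y]=U_q\varphi[x,y]+O(\alpha^6r_j),\qquad x,y\in\D_q.
\]
\end{lemma}
\begin{proof}
Rescale so that $100r_j=1$. Put $w_x=\varphi[x,q]$ and $G(x,y)=\frac12\big(d(x,q)^2+d(y,q)^2-d(x,y)^2\big)$. Then $G(x,y)=\langle w_x,w_y\rangle+O(\eps)$. We search for anchors $a_1,\dots,a_k\in\D_q$, a matrix $Z\in[-2,2]^{k\times k}$, and vectors $c(x)\in[-1,1]^k$ for $x\in\D_q$, with entries on a grid of mesh $\eps$, such that
\[
\big\|Z^TZ-(G(a_i,a_l))_{i,l}\big\|\leq C\eps,\qquad
G(x,x)-2\sum_ic_i(x)G(x,a_i)+\sum_{i,l}c_i(x)c_l(x)G(a_i,a_l)\leq C\eps .
\]
Once the anchors are fixed, $Z$ and the vectors $c(x)$ are searched for separately, so the time is polynomial.

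A solution exists for a large absolute constant $C$. Indeed, choose among the $w_x$ a basis of their span with maximal volume, and pad the list of anchors with $q$. By Cramer's rule, every $w_x$ has coefficients in $[-1,1]$ in this basis. Round these coefficients and the anchor coordinates to the grid.

For any solution, let $Y$ have columns $w_{a_i}$. Then $\|Y^TY-Z^TZ\|=O(\eps)$ and $\|w_x-Yc(x)\|^2=O(\eps)$. By Lemma \ref{lem:polar}(a), $L_q(x)=Zc(x)$ equals $U_qw_x+O(\sqrt\eps)$.
\end{proof}

Two models agree on their overlap up to an orthogonal matrix. The next lemma removes the reflections. The orientation that it finds need not be that of $\varphi$.

\begin{lemma}\label{lem:orient}
After reflecting some of the models, the following holds. For all $q\in N_i$ and $q'\in N_j$ with $i\leq j$, we can compute a rotation $R$ such that
\[
L_{q'}[x,y]=RL_q[x,y]+O(\alpha^6r_j),\qquad x,y\in\D_q\cap\D_{q'}.
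\]
\end{lemma}
\begin{proof}
Fix an $\alpha^6$-dense set of orthogonal matrices of polynomial size. Call a sign \emph{allowed} for $(q,q')$ if some matrix in this set has that determinant and satisfies the estimate with error at most $C\alpha^6r_j$. For a large absolute constant $C$, Lemma \ref{lem:model} shows that $\det U_q\det U_{q'}$ is allowed.

Introduce unknown signs $\sigma_q$. Whenever only one sign is allowed for $(q,q')$, require $\sigma_q\sigma_{q'}$ to equal it. This system is satisfied by $\sigma_q=\det U_q$, so a graph search finds a solution. For that solution, $\sigma_q\sigma_{q'}$ is allowed for every pair. Compose $L_q$ with a fixed reflection whenever $\sigma_q=-1$. Every pair is then matched by a matrix of determinant $1$.
\end{proof}

\section{Frame Alignment with Twisting and Averaging}\label{sec:frames}

A \emph{frame} at $q\in N_j$ is a map $A_q=R_qL_q$, where $R_q$ is a rotation. Every frame satisfies
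\begin{equation}\label{length}
\|A_q[x,y]\|=d(x,y)+O(\alpha^6r_j),\qquad x,y\in\D_q,
\end{equation}
and Lemma \ref{lem:orient} holds for frames as well. We want frames that nearly agree without any further rotation. Within level $j$, we require
\begin{equation}\label{H}
\|A_q[x,y]-A_{q'}[x,y]\|\leq\alpha d(x,y)+\alpha^3r_j
\quad\text{if } d(q,q')\leq10r_j,\ \ x,y\in\B(q,20r_j).
\end{equation}
Between levels, we require, for $p\in N_{j-1}$ and $q\in N_j$,
\begin{equation}\label{V}
A_p[x,y]=A_q[x,y]+O(\alpha r_{j-1})
\quad\text{if } d(p,q)\leq5r_j,\ \ x,y\in\B(p,20r_{j-1}).
\end{equation}

It is not enough to copy each frame to the level below. If a ball is almost a segment, two frames can satisfy (\ref{H}) and still differ by a large rotation about this segment. That rotation becomes visible at a finer scale. We spread it along the segment, which we call twisting. We then average neighboring frames, so that the errors do not grow from level to level. Algorithm \ref{alg} lists the steps, and the next two subsections define them.

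\begin{algorithm}[tb]
\caption{Embedding by Twisting and Averaging}\label{alg}
\begin{algorithmic}
\STATE Compute the oriented models of Section \ref{sec:models}. Set $A_q=L_q$ for $q\in N_J$.
\FOR{$j=J,J-1,\dots,1$}
\STATE Choose an $\alpha r_j$-net $N'$ and compute $\tilde A_u$, $u\in N'$, by (\ref{twist}).
\STATE Compute the frames $A_p$, $p\in N_{j-1}$, by (\ref{average}).
\ENDFOR
\STATE Glue the frames as in Theorems \ref{thm:log} and \ref{thm:holder}, and return the better embedding.
\end{algorithmic}
\end{algorithm}

Condition (\ref{H}) is trivial at level $J$. In the rest of this section we assume it at level $j$ and write
\[
r=r_j,\qquad s=\alpha r,\qquad \beta=10^5\alpha .
\]

\subsection{Twisting}

Let $N'$ be an $s$-net, and let $q(u)$ be a point of $N_j$ nearest to $u\in N'$. A \emph{contact} of two distinct points $q,q'\in N_j$ is a pair $u,u'\in N'$ with $d(u,u')\leq10s$, $q(u)=q$ and $q(u')=q'$. If a contact exists, then $r<d(q,q')\leq3r$. Order each such pair $(q,q')$ arbitrarily, and use Lemma \ref{lem:orient} to fix a rotation $R=R_{qq'}$ with
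\begin{equation}\label{transition}
A_{q'}[x,y]=RA_q[x,y]+O(\alpha^6r),\qquad x,y\in\D_q\cap\D_{q'}.
\end{equation}
Together with (\ref{H}), this gives
\begin{equation}\label{moves}
\|(R-I)A_q[x,y]\|\leq\alpha d(x,y)+2\alpha^3r,\qquad x,y\in\B(q,20r).
\end{equation}
Call the pair \emph{twisted} if $\|R-I\|>\beta$. Choose one contact of each twisted pair, and call its point $m$ with $q(m)=q$ the \emph{center} of the pair. The following lemma says that twisted pairs are isolated. It is the only step that fails in higher dimensions.

\begin{lemma}\label{lem:isolated}
Let $m$ be the center of a twisted pair $(q,q')$. Every contact with a point in $\B(m,0.3r)$ is a contact of $q$ and $q'$. Every contact of $q$ and $q'$ lies in $\B(m,r/20)$.
\end{lemma}
\begin{proof}
The proof has three steps.

Step 1. If $k\leq2$, then $\|(R-I)w\|=\|R-I\|\|w\|$ for all $w$. Taking $(x,y)=(q',q)$ in (\ref{moves}) gives $\|R-I\|\leq8\alpha$, so no pair is twisted. If $k=3$, then $\|(R-I)w\|$ is $\|R-I\|$ times the distance from $w$ to the axis of $R$. By (\ref{moves}), $A_q[x,q]$ is within $21\cdot10^{-5}r$ of the axis for all $x\in\B(q,20r)$. Let $t(x)$ be its coordinate along the axis, and put $\tau=10^{-3}r$. By (\ref{length}),
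\[
\big|\,|t(x)-t(y)|-d(x,y)\big|\leq\tau,\qquad x,y\in\B(q,20r).
\]
We have $t(q)=0$, and we may take $t(q')=\ell\geq r-\tau$.

Step 2. A point $u$ of a contact of $q$ and $q'$ satisfies $|d(u,q)-d(u,q')|\leq20s\leq\tau$. Hence $\big||t(u)|-|t(u)-\ell|\big|\leq3\tau$, which forces $|t(u)-\ell/2|\leq1.5\tau$. This applies to $m$ too, so $d(u,m)\leq4\tau$. This proves the second claim, and it also gives $d(m,q)\leq\ell/2+2.5\tau$.

Step 3. Let $q''\in N_j\setminus\{q,q'\}$. We show that $d(m,q'')\geq d(m,q)+0.9r$. This is clear outside $\B(q,20r)$. Inside that ball, $d(m,q'')\geq d(m,q)$ gives $|t(q'')-\ell/2|\geq\ell/2-5\tau$. Since $t(q'')$ is at distance at least $r-\tau$ from both $0$ and $\ell$, it follows that $|t(q'')-\ell/2|\geq\ell/2+r-\tau$. Therefore
\[
d(m,q'')\geq\ell/2+r-3.5\tau\geq d(m,q)+r-6\tau .
\]
Consequently $q(u)\in\{q,q'\}$ for all $u\in N'\cap\B(m,0.4r)$, which proves the first claim.
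\end{proof}

In particular, the centers of different twisted pairs are more than $0.3r$ apart. For $0\leq\theta\leq1$, let $R^\theta$ be the rotation with the same axis as $R$ and with $\theta$ times its angle, the angle being taken in $[0,\pi]$. We can now define, for $u\in N'$,
\begin{equation}\label{twist}
\tilde A_u=\begin{cases}
R_{qq'}^{\theta(u)}A_q,&\text{if $(q,q')$ is twisted with center $m$, $q(u)=q$ and $d(u,m)\leq r/10$},\\
A_{q(u)},&\text{otherwise},
\end{cases}
\end{equation}
where $\theta(u)=\min\{1,\,2-20d(u,m)/r\}$.

\begin{lemma}\label{lem:twist}
(a) For $u,u'\in N'$ with $d(u,u')\leq10s$, we can compute a rotation $\tilde R_{uu'}$ such that $\|\tilde R_{uu'}-I\|\leq\beta$ and
\[
\tilde A_{u'}[x,y]=\tilde R_{uu'}\tilde A_u[x,y]+O(\alpha^6r),\qquad x,y\in\B(u,50r).
\]
(b) For $x,y\in\B(q(u),20r)$, we have $\|\tilde A_u[x,y]-A_{q(u)}[x,y]\|\leq\alpha d(x,y)+2\alpha^3r$.
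\end{lemma}
\begin{proof}
For (a), there are three cases. If $q(u)=q(u')$, then at most one center affects $u$ and $u'$, and their exponents differ by at most $200\alpha$, an unaffected point having exponent $0$. The two maps differ by a rotation of angle at most $200\pi\alpha\leq\beta$.

If $u,u'$ is a contact of a pair that is not twisted, then neither point is affected, by Lemma \ref{lem:isolated}. We take the rotation in (\ref{transition}) or its inverse.

If $u,u'$ is a contact of a twisted pair $(q,q')$, then by Lemma \ref{lem:isolated} the two maps are $R_{qq'}A_q$ and $A_{q'}$. We take the identity and use (\ref{transition}).

Part (b) follows from (\ref{moves}), since $\|(R^\theta-I)w\|\leq\|(R-I)w\|$.
\end{proof}

\subsection{Averaging}

For $p\in N_{j-1}$, let the weights $\omega_u(p)$, $u\in N'$, be proportional to $\max\{0,2s-d(u,p)\}$ and sum to $1$. Let $u_0$ be a point of $N'$ nearest to $p$. Let $Q_p$ be the polar factor of $S_p=\sum_u\omega_u(p)\tilde R_{u_0u}$, which is a rotation by Lemma \ref{lem:polar}(b). Using Lemma \ref{lem:orient}, choose the frame $A_p$ so that
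\begin{equation}\label{average}
A_p[x,y]=Q_p\tilde A_{u_0}[x,y]+O(\alpha^6r),\qquad x,y\in\D_p.
\end{equation}

\begin{lemma}\label{lem:average}
The frames $A_p$ satisfy (\ref{H}) at level $j-1$, and they satisfy (\ref{V}).
\end{lemma}
\begin{proof}
Let $\bar A_p=\sum_u\omega_u(p)\tilde A_u$. By Lemma \ref{lem:twist}(a), $\bar A_p[x,y]=S_p\tilde A_{u_0}[x,y]+O(\alpha^6r)$. Since $\|Q_p-S_p\|\leq2\beta^2$, we obtain
\begin{equation}\label{rigid}
A_p[x,y]=\bar A_p[x,y]+O\big(\alpha^2d(x,y)+\alpha^6r\big),\qquad x,y\in\D_p.
\end{equation}
Let $p'\in N_{j-1}$ with $d(p,p')\leq10r_{j-1}=10\alpha s$. Only $O(1)$ weights are nonzero at $p$ or $p'$, and their indices are within $4s$ of $u_0$. The normalizing sums are at least $s$. Hence $\sum_u|\omega_u(p)-\omega_u(p')|=O(\alpha)$. For $x,y\in\B(p,20r_{j-1})$, Lemma \ref{lem:twist}(a) gives
\[
(\bar A_p-\bar A_{p'})[x,y]=\sum_u\big(\omega_u(p)-\omega_u(p')\big)(\tilde A_u-\tilde A_{u_0})[x,y]
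=O\big(\alpha^2d(x,y)+\alpha^6r\big).
\]
By (\ref{rigid}), the frames $A_p$ and $A_{p'}$ differ on $[x,y]$ by $O(\alpha^2d(x,y)+\alpha^4r_{j-1})$. As $\alpha$ is small, this is (\ref{H}) at level $j-1$.

Next, $\|Q_p-I\|=O(\alpha)$ and $\alpha^3r=\alpha r_{j-1}$. So (\ref{average}) and Lemma \ref{lem:twist}(b) give (\ref{V}) for $q=q(u_0)$. Any other $q$ with $d(p,q)\leq5r$ is within $7r$ of $q(u_0)$, and (\ref{H}) at level $j$ extends the estimate to it.
\end{proof}

By induction, Algorithm \ref{alg} produces frames that satisfy (\ref{H}) and (\ref{V}) at all levels.

\section{Distortion Analysis}\label{sec:analysis}

We glue the frames in two ways. The first turns them into target vectors for all pairs and integrates these by shortest paths.

\begin{theorem}\label{thm:log}
Let $k\leq3$. There is an absolute constant $c>0$ such that, if $c_k(X)\leq1+\eps$ and $\eps^{1/12}\log n\leq c$, then an embedding of $X$ into $\R^k$ with distortion $1+O(\eps^{1/12}\log n)$ can be computed in time polynomial in the input size and $1/\eps$.
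\end{theorem}
\begin{proof}
The proof has three steps.

Step 1. Say that a pair $\{x,y\}$ has level $j$ if $r_{j-1}<d(x,y)\leq r_j$. Choose for it a point $q\in N_j$ within $r_j$ of $x$ or $y$, and set $v(x,y)=A_q[x,y]=-v(y,x)$. Set $v(x,x)=0$. By (\ref{length}), $\|v(x,y)\|=(1+O(\alpha^4))d(x,y)$.

Consider a triangle whose longest side has length $\ell$ and level $j$, and let $q_0$ be the point chosen for this side. We claim that $v(x,y)=A_{q_0}[x,y]+O(\alpha\ell)$ for each side. For a side of level $j$, this follows from (\ref{H}), since $\alpha^3r_j\leq\alpha\ell$. For a side of level $j-1$, it follows from (\ref{V}). A side of lower level has length at most $\alpha^2\ell$, and both vectors are $O(\alpha\ell)$ by (\ref{length}). The vectors $A_{q_0}[\cdot,\cdot]$ sum to zero around the triangle. Hence, with $\xi=O(\alpha)$,
\begin{equation}\label{triangle}
\|v(x,y)+v(y,z)+v(z,x)\|\leq\xi\max\{d(x,y),d(y,z),d(z,x)\}.
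\end{equation}

Step 2. Every path $x_0,\dots,x_m$ with $m\leq2^h$ satisfies
\[
\Big\|\sum_{i=1}^mv(x_{i-1},x_i)-v(x_0,x_m)\Big\|\leq\xi h\sum_{i=1}^md(x_{i-1},x_i).
\]
This follows by induction on $h$: split the path at its middle point, and apply (\ref{triangle}) to this point and the two ends. From now on, let $h=\lceil\log_2n\rceil$.

Step 3. Fix a coordinate $i$, and give the arc $(x,y)$ the weight $v_i(x,y)+\xi h\,d(x,y)$. By Step 2, no simple cycle has negative weight. Let $F_i(x)$ be the least weight of a path from $x$ to a fixed root. Then $F_i(x)-F_i(y)\leq v_i(x,y)+\xi h\,d(x,y)$. Exchanging $x$ and $y$ gives
\[
|F_i[x,y]-v_i(x,y)|\leq\xi h\,d(x,y).
\]
Thus $\|F[x,y]\|=(1+O(\alpha\log n))d(x,y)$.
\end{proof}

For constant $\eps$, the error in Theorem \ref{thm:log} may exceed the distance itself. The second gluing avoids this by letting the errors multiply, as in Reifenberg's construction. We prove the following lemma in Appendix B.

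\begin{lemma}\label{lem:charts}
We can compute maps $F_j:X\to\R^k$ and invertible matrices $M_j(x)$ for $0\leq j\leq J$, with $M_J(x)=I$, such that for $j\geq1$:

(a) $M_j(x)^{-1}M_{j-1}(x)=I+O(\alpha)$ and $M_j(x)^{-1}(F_{j-1}(x)-F_j(x))=O(\alpha r_{j-1})$.

(b) If $r_{j-1}<d(x,y)\leq r_j$, then $M_j(x)^{-1}M_j(y)=I+O(\alpha)$ and
\[
\|M_j(x)^{-1}F_j[x,y]\|=(1+O(\alpha))d(x,y).
\]
\end{lemma}

\begin{theorem}\label{thm:holder}
Let $k\leq3$. There is an absolute constant $\eps_0>0$ such that, if $c_k(X)\leq1+\eps$ and $\eps\leq\eps_0$, then an embedding of $X$ into $\R^k$ with distortion $(2\Delta)^{O(\eps^{1/12})}$ can be computed in time polynomial in the input size and $1/\eps$.
\end{theorem}
\begin{proof}
We return $F_0$. By Lemma \ref{lem:charts}(a),
\[
M_j(x)^{-1}(F_0(x)-F_j(x))=O\Big(\alpha\sum_{i=1}^j2^{j-i}r_{i-1}\Big)=O(\alpha r_{j-1}).
\]
For a pair of level $j$, apply this at $x$ and at $y$. With Lemma \ref{lem:charts}(b), it gives
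\[
\|M_j(x)^{-1}F_0[x,y]\|=(1+O(\alpha))d(x,y).
\]
By (a), both $M_j(x)$ and its inverse have norm at most $e^{O(\alpha J)}$. The distortion is therefore at most $e^{O(\alpha J)}=(2\Delta)^{O(\alpha)}$.
\end{proof}

Exact real arithmetic is not needed. Each computed rotation may be replaced by a rational rotation within $\alpha^6$ of it, and the quantities in Appendix B may be rounded to $O(J\log(1/\alpha))$ bits. These changes are absorbed by the error terms. They do not accumulate, because (\ref{H}) and (\ref{G}) are established anew at each level.

\section{Hardness in Dimension Four and Higher}\label{sec:hard}

In $\R^4$, a rotation can fix a whole plane. The angle of twisting is then a circle-valued function of two variables, and it has winding numbers. We use them to encode the following problem. Given clauses of four variables each, are there signs $\sigma_i=\pm1$ that sum to zero in every clause? This problem, positive 2-in-4 satisfiability, is NP-complete by Schaefer's theorem \cite{Schaefer}. We also use Kirszbraun's theorem \cite{Kirszbraun}: a Lipschitz map from a subset of a Euclidean space to a Euclidean space extends to the whole space with the same Lipschitz constant.

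\subsection{The Construction}

Fix $k\geq4$. Suppose that there are at most $M$ variables and at most $M$ clauses, and let $T\geq M$ be a large integer. We write the points of $\R^{k+1}$ as $(p,z)$ with $p\in\R^{k-2}$ and $z\in\C\times\R$, and we identify $\R^k$ with $\R^{k-2}\times\C$. The \emph{height} of $(p,z)$ is $\|z\|$. Let $C(h)=\{z\in\C:|z|=h\}$. Real intervals in the second factor are placed on the real axis of $\C$.

The layout lies in a coordinate plane of $\R^{k-2}$. Clause $c\geq1$ has the rectangle $\mathcal R_c=T([50c,50c+40]\times[0,10])$ with four \emph{punctures} $a_{ct}=T(50c+8t,5)$, $1\leq t\leq4$. Variable $i\geq1$ has the horizontal segment $H_i$ from $o_i=T(0,-10i)$ to $T(50M+40,-10i)$. If $i$ is the $t$-th variable of clause $c$, let $b_{ct}=T(50c+8t,-10i)$. The compact set $Z\subset\R^{k+1}$ is the union of the following pieces.

\begin{enumerate}
\item The $(k-2)$-dimensional sphere $\Pi=\partial\big([-100MT,100MT]^{k-2}\times[-T,0]\big)$. Its top face has height $0$.
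\item For each variable $i$, a set $V_i$. It contains the unit ball of $\R^k$ centered at $(o_i,0)$ and the tube $H_i\times C(T^{-2})$. For each occurrence $(c,t)$ of $i$, it also contains
\[
\{b_{ct}\}\times\bigcup_{T^{-2}\leq h\leq T^{-1}}C(h),\qquad
[b_{ct},a_{ct}]\times C(T^{-1}),\qquad
\{a_{ct}\}\times\bigcup_{T^{-1}\leq h\leq1}C(h).
\]
\item For each clause $c$, the \emph{cap} $(\partial\mathcal R_c\times[1,T])\cup(\mathcal R_c\times\{T\})$.
\item For each clause $c$, a \emph{sheet}: the closure of the graph of a unit vector field $e$ on the punctured rectangle. Near a puncture $a$, write $p-a=T\rho e^{\mathrm i\vartheta}$. Then $e(p)\in\C\times\R$ is the normalization of
\[
(e^{\mathrm i\vartheta},0)\ \text{ for }\rho\leq1,\qquad
((2-\rho)e^{\mathrm i\vartheta},\rho-1)\ \text{ for }1\leq\rho\leq2,\qquad
(\rho-2,3-\rho)\ \text{ for }2\leq\rho\leq3 .
\]
Elsewhere $e=(1,0)$.
\end{enumerate}

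A sheet and its cap form a sphere with four holes, whose boundary circles are $\{a_{ct}\}\times C(1)$. Only the sheets use the last coordinate.

\subsection{Satisfiable Instances}

\begin{lemma}\label{lem:yes}
If the instance is satisfiable, then $Z$ embeds into $\R^k$ with distortion $1+O(T^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a solution. The four signs of a clause sum to zero. Hence the punctured rectangle carries a field $e'$ with values in $C(1)$ that equals $e^{\mathrm i\sigma_i\vartheta}$ for $\rho\leq1$ at a puncture of variable $i$, and equals $1$ within distance $T$ of $\partial\mathcal R_c$. There are only six sign patterns, and all rectangles are copies of one figure scaled by $T$. So we may take $e'$, like $e$, to be $O(1/T)$-Lipschitz on the set where $\rho\geq1/2$ for all punctures.

Define the embedding as follows. It fixes the set $Y$ formed by $\Pi$ and the caps. On $V_i$, it is the identity if $\sigma_i=1$ and the reflection $(p,z)\mapsto(p,\bar z)$ if $\sigma_i=-1$. On a sheet, it replaces $e$ by $e'$. These definitions agree on the intersections.

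The map preserves $p$ and the height. For points over $p,p'$ with heights $h\geq h'$, the distances before and after are both within $h'$ of $(\|p-p'\|^2+h^2)^{1/2}$. Therefore
\begin{equation}\label{change}
\text{a distance changes by at most twice the smaller height.}
\end{equation}
Only points of height at most $1$ move. So (\ref{change}) settles all pairs at distance at least $\sqrt T$. For closer pairs, there are five cases.
\begin{enumerate}
\item Both points are in $V_i\cup Y$. On this set the map is an isometry, since the reflection fixes $Y$.
\item The points are in $V_i$ and $V_l$ with $i\neq l$. By the layout, one lies on a vertical tube and the other on a horizontal tube. Their heights are $T^{-1}$ and $T^{-2}$, so the relative change is $O(1/T)$ by (\ref{change}).
\item One point is on a sheet and the other is in $V_i$. If the latter has height at most $1/T$, the relative change is $O(1/T)$ by (\ref{change}). Otherwise it lies over a puncture, the sheet point has $\rho\leq1$, and both are moved by the same isometry.
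\item One point is on a sheet and the other is in $Y$. Either the latter has height $0$, or it lies over $\partial\mathcal R_c$ and both points are fixed. The distance does not change.
\item Both points are on a sheet. If both have $\rho\leq1$ for one puncture, they are moved by the same isometry. Otherwise both have $\rho\geq1/2$ for all punctures, and the distances before and after are $(1+O(T^{-2}))\|p-p'\|$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Unsatisfiable Instances}

\begin{lemma}\label{lem:no}
Let $X_0\subset Z$ be a finite set such that every point of $Z$ is within $3\delta$ of $X_0$. If $X_0$ embeds into $\R^k$ with distortion $D<1/(12T^2\delta)$, then the instance is satisfiable.
\end{lemma}
\begin{proof}
The proof has four steps. Let $h=T^{-2}$.

Step 1. Scale the embedding $f$ so that it is noncontracting and $D$-Lipschitz, and extend it to a $D$-Lipschitz map on $Z$. Then
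\[
\|f(x)-f(y)\|\geq\|x-y\|-12D\delta>\|x-y\|-h,\qquad x,y\in Z .
\]
So $\Phi(x,y)=f[x,y]/\|f[x,y]\|$ is a continuous map from $\Omega=\{(x,y)\in Z^2:\|x-y\|\geq h\}$ to $S^{k-1}$.

Step 2. Let $W$ be the union of the tubes, annuli, sheets and caps. Then $W\times\Pi\subset\Omega$. Orient $\Pi$. For a $1$-cycle $\gamma$ in $W$, let $\lambda(\gamma)$ be the degree of $\Phi$ on the $(k-1)$-cycle $\gamma\times\Pi$. This defines a homomorphism $H_1(W;\mathbb Z)\to\mathbb Z$.

Orient all circles $\{p\}\times C(\cdot)$ counterclockwise. Those on the tubes and annuli of $V_i$ are homologous in $W$, so they have a common value $\sigma_i$. The four circles over the punctures of a clause together bound its sheet and cap. Hence the $\sigma_i$ sum to zero in every clause. It remains to show that $\sigma_i=\pm1$.

Step 3. Move $(o_i,0)$ to the origin, and let $B\subset Z$ be the unit ball of $\R^k$. Let $\Gamma$ be the disk $\{0\}\times\{z\in\C:|z|\leq h\}$, so that $\sigma_i=\lambda(\partial\Gamma)$. Let $P$ be the ball of radius $h$ about the origin in the top face of $\Pi$. The chain $\Gamma\times(\Pi-P)$ lies in $\Omega$, and its boundary is $\partial\Gamma\times\Pi-\partial(\Gamma\times P)$. So $\sigma_i$ is the degree of $\Phi$ on $\partial(\Gamma\times P)$.

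On this cycle, the homotopy $(x,y)\mapsto(x-ty,(1-t)y)$, $0\leq t\leq1$, stays in $B\times B$ and preserves $x-y$. It therefore stays in $\Omega$. It ends at $\Sigma\times\{0\}$, where $\Sigma$ is the boundary of the convex body $\Gamma-P\subset\R^k$. Pushing $\Sigma$ radially to $\partial B$ shows that $\sigma_i=\pm\deg(f,B,f(0))$, where $\deg$ is the Brouwer degree.

Step 4. Let $\pi$ be the orthogonal projection onto $\R^k$. The map $f(x)\mapsto\pi(x)$, $x\in X_0$, is $1$-Lipschitz. Extend it to a $1$-Lipschitz map $g:\R^k\to\R^k$. Then $\|g(f(w))-w\|\leq6D\delta<h$ on $B$, so $\deg(g\circ f,B,0)=1$. The product formula \cite[Theorem 5.1]{Deimling} states that
\[
\deg(g\circ f,B,0)=\sum_U\deg(f,B,U)\deg(g,U,0),
\]
where $U$ runs over the bounded components of $\R^k\setminus f(\partial B)$. If the term of $U$ is nonzero, then $U\subset f(B)$ and $U$ contains a zero of $g$. Such a zero lies in $f(\frac12B)$. This set is connected, and it misses $f(\partial B)$ by Step 1. So $U$ is the component of $f(0)$, and only one term is nonzero. Thus $\deg(f,B,f(0))$ divides $1$.
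\end{proof}

\begin{theorem}\label{thm:hard}
For every $k\geq4$ and $\eta>0$ there is $\kappa>0$ such that the following is NP-hard. Given a set $X$ of $n$ rational points in $\R^{k+1}$ with aspect ratio at most $n$, distinguish
\[
c_k(X)\leq1+n^{-\kappa}\qquad\text{from}\qquad c_k(X)>n^{1/k-\eta}.
\]
\end{theorem}
\begin{proof}
Fix an integer $\nu\geq k$ with $(\nu-2)/(k\nu+1)>1/k-\eta$, and let $\delta=T^{-\nu}$. By a greedy choice from a fine sample, take $X_0\subset Z$ with pairwise distances at least $\delta$ and with every point of $Z$ within $3\delta$ of it. Move each point by at most $\delta/T$ to a rational point, and call the result $X$. This changes the distances by factors $1+O(1/T)$.

Each unit ball contributes $\Theta(\delta^{-k})$ points. The rest of $Z$ is covered by $O(M)$ images of a unit cube of dimension at most $k-2$ under $O(MT)$-Lipschitz maps, using polar coordinates at the punctures. It contributes $O(M(MT/\delta)^{k-2})=O(T\delta^{-k})$ points. Hence
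\[
\Omega(T^{k\nu})\leq n\leq O(T^{k\nu+1}),
\]
and the construction takes polynomial time. The aspect ratio is $O(T^{\nu+2})\leq n$.

If the instance is satisfiable, Lemma \ref{lem:yes} gives $c_k(X)\leq1+O(T^{-1/2})\leq1+n^{-\kappa}$ with $\kappa=1/(4k\nu+4)$. Otherwise, Lemma \ref{lem:no} gives $c_k(X)\geq T^{\nu-2}/13>n^{1/k-\eta}$. Both inequalities hold once $T$ exceeds a constant depending on $k$ and $\eta$.
\end{proof}

\subsection{Comparison to the Constant Distortion Regime}

\begin{corollary}\label{cor}
Fix $k$, $a\geq1$ and $0<\eta<1/k$. Consider distinguishing $c_k(X)\leq1+\eps$ from $c_k(X)>n^\eta$ for metrics of aspect ratio at most $n^a$. If $k\leq3$, this can be done in polynomial time for all sufficiently small constants $\eps>0$. If $k\geq4$, it is NP-hard for every $\eps>0$.
\end{corollary}
\begin{proof}
For $k\leq3$, choose $\eps$ so that the bound of Theorem \ref{thm:holder} is at most $n^\eta$. Run the algorithm within its time bound, and accept if it returns an embedding of distortion at most $n^\eta$. For $k\geq4$, use Theorem \ref{thm:hard}. Rounding all distances up to multiples of $\delta/T$ gives a rational metric and changes them by factors $1+O(1/T)$.
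\end{proof}

Table \ref{table} places this result between the two previously known regimes.

\begin{table}[h]
\caption{Complexity of distinguishing the promised distortion from distortion $n^\eta$, for small $\eta>0$. The algorithm in the middle row assumes polynomial aspect ratio.}\label{table}
\begin{center}
\begin{tabular}{c||c|c}\hline
Promised distortion & $k=3$ & $k\geq4$\\\hline\hline
$1$ & polynomial \cite{Schoenberg} & polynomial \cite{Schoenberg}\\\hline
$1+\eps$ & polynomial (Theorem \ref{thm:holder}) & NP-hard (Theorem \ref{thm:hard})\\\hline
constant $D_0$ & NP-hard \cite{MS} & NP-hard \cite{MS}\\\hline
\end{tabular}
\end{center}
\end{table}

\section{Conclusions}

We have shown that a nearly isometric promise makes embedding into $\R^k$ tractable for $k\leq3$, and that it does not prevent polynomial inapproximability for $k\geq4$. In dimension three, a large rotation that is invisible at some scale can occur only along a segment, where it can be spread out. In dimension four, such rotations carry winding numbers, which can encode satisfiability.

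Two questions remain. 1. For constant $\eps$ and $k\in\{2,3\}$, our bound is a small power of the aspect ratio, not a constant. Can one reach distortion $1+o(1)$ as $\eps\to0$, with no dependence on $n$ or $\Delta$? 2. For $k\geq4$, how many extra target dimensions make problem (\ref{problem}) tractable?

\section*{Appendix A}

\begin{proof}[Proof of Lemma \ref{lem:polar}]
For (a), let $Q_Y,Q_Z$ be polar factors and $U=Q_ZQ_Y^T$. Then $\|Z-UY\|=\|(Z^TZ)^{1/2}-(Y^TY)^{1/2}\|$. Now use $\|A^{1/2}-B^{1/2}\|\leq\|A-B\|^{1/2}$, valid for positive semidefinite $A,B$ \cite[Theorem X.1.1]{Bhatia}.

For (b), write $S=\sum_u\omega_uR_u$. Then
\[
I-S^TS=\frac12\sum_{u,u'}\omega_u\omega_{u'}(R_u-R_{u'})^T(R_u-R_{u'}).
\]
So every singular value $\sigma$ of $S$ satisfies $0\leq1-\sigma\leq1-\sigma^2\leq2\beta^2$, which bounds $\|Q-S\|$. Since $\|S-I\|<1$, we have $\det S>0$ and $\det Q=1$.
\end{proof}

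\section*{Appendix B}

\begin{proof}[Proof of Lemma \ref{lem:charts}]
For each $q\in N_j$ we construct a vector $c_q$ and an invertible matrix $M_q$, starting from $c_q=0$ and $M_q=I$ at level $J$. Let $\chi(t)=\max\{0,4-t\}^3$, which is $C^2$, and put
\[
P_q(x)=c_q+M_qA_q[x,q],\qquad
\psi_q(x)=\frac{\chi(d(x,q)^2/r_j^2)}{\sum_{q'\in N_j}\chi(d(x,q')^2/r_j^2)},\qquad
F_j=\sum_{q\in N_j}\psi_qP_q .
\]
Each $\psi_q$ is $O(1/r_j)$-Lipschitz and is supported in $\B(q,2r_j)$. Let $M_j(x)$ be the matrix of a point of $N_j$ nearest to $x$. We maintain, for $q,q'\in N_j$ with $d(q,q')\leq10r_j$,
\begin{equation}\label{G}
\|M_q^{-1}M_{q'}-I\|\leq K\alpha,\qquad \|M_q^{-1}(c_{q'}-P_q(q'))\|\leq K\alpha r_j .\tag{B.1}
\end{equation}
Here $K\geq1$ is an absolute constant chosen in Step 3, and $\alpha$ is small in terms of $K$. Until then, the implied constants do not depend on $K$. Assume (\ref{G}) at level $j$, and write $r=r_j$ and $r'=r_{j-1}=\alpha^2r$.

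Step 1. Fix $q_0\in N_j$ and write $A,M,P$ for $A_{q_0},M_{q_0},P_{q_0}$. For $q\in N_j\cap\B(q_0,10r)$, let
\[
E_q(x)=M^{-1}(P_q(x)-P(x))=M^{-1}(c_q-P(q))+M^{-1}M_qA_q[x,q]-A[x,q].
\]
By (\ref{G}) and (\ref{H}), for $x,y\in\B(q_0,3r)$,
\begin{equation}\label{E}
E_q(x)=O(K\alpha r),\qquad E_q[x,y]=(M^{-1}M_q-I)A[x,y]+O(\alpha d(x,y)+\alpha r').\tag{B.2}
\end{equation}
Since the $\psi_q$ sum to $1$,
\begin{equation}\label{product}
M^{-1}F_j[x,y]=A[x,y]+\sum_q\psi_q(y)E_q[x,y]+\sum_q\psi_q[x,y]E_q(x).\tag{B.3}
\end{equation}

Step 2. Let $p\in N_{j-1}$, and take $q_0$ nearest to $p$. With $q,q'$ ranging over $N_j\cap\B(p,5r)$, define
\[
\Psi_q(w)=\frac{\chi(\|w+A[p,q]\|^2/r^2)}{\sum_{q'}\chi(\|w+A[p,q']\|^2/r^2)},\qquad g_q(p)=\nabla\Psi_q(0).
\]
Then $\sum_qg_q(p)=0$, $g_q(p)=O(1/r)$, and $g_q(p)=0$ if $d(p,q)>3r$. Set
\[
c_p=F_j(p),\qquad M_p=\sum_q\psi_q(p)M_q+\sum_qP_q(p)g_q(p)^T .
\]
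It follows that
\begin{equation}\label{Mp}
M^{-1}M_p=I+\sum_q\psi_q(p)(M^{-1}M_q-I)+\sum_qE_q(p)g_q(p)^T=I+O(K\alpha).\tag{B.4}
\end{equation}
In particular, $M_p$ is invertible.

Let $x\in\B(p,20r')$. By (\ref{length}), $\psi_q(x)=\Psi_q(A[x,p])+O(\alpha^6)$. Taylor's formula gives $\psi_q[x,p]=\langle g_q(p),A[x,p]\rangle+O(\alpha^4)$. Insert this and (\ref{E}) into (\ref{product}) with $y=p$. Replacing $E_q(x)$ by $E_q(p)$ in the last sum costs $O(K\alpha^3r')$, and so does the Taylor remainder. Comparing with (\ref{Mp}), we obtain
\[
M^{-1}F_j[x,p]=M^{-1}M_pA[x,p]+O(\alpha r').
\]
By (\ref{V}), we may replace $A$ by $A_p$. Thus
\begin{equation}\label{affine}
M_p^{-1}(F_j(x)-P_p(x))=O(\alpha r'),\qquad x\in\B(p,20r').\tag{B.5}
\end{equation}

Step 3. Let $p'\in N_{j-1}$ with $d(p,p')\leq10r'$. Taking $x=p'$ in (\ref{affine}) gives the second inequality of (\ref{G}) at level $j-1$, once $K$ is at least the implied constant in (\ref{affine}). We fix $K$ in this way.

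The identity in (\ref{Mp}) also holds for $p'$ with the same $q_0$, because $\sum_qg_q(p')=0$. We have $\psi_q[p,p']=O(\alpha^2)$ and $E_q[p,p']=O(K\alpha r')$. By (\ref{H}), the vectors that define $g_q(p)$ and $g_q(p')$ differ by $O(\alpha r)$, so $g_q(p)-g_q(p')=O(\alpha/r)$. Subtracting the two identities gives $M^{-1}(M_p-M_{p'})=O(K\alpha^2)$. For small $\alpha$, this yields the first inequality of (\ref{G}) at level $j-1$.

Step 4. Now $K$ is an absolute constant. The statements about matrices in (a) and (b) follow from (\ref{G}) and (\ref{Mp}). Since $F_{j-1}(x)-F_j(x)=\sum_p\psi_p(x)(P_p(x)-F_j(x))$, the rest of (a) follows from (\ref{affine}). For the rest of (b), take $q_0$ nearest to $x$. As $d(x,y)>r'$, (\ref{E}) and (\ref{product}) give $M^{-1}F_j[x,y]=A[x,y]+O(\alpha d(x,y))$, and (\ref{length}) completes the proof.
\end{proof}

\end{document}
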